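\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[left=3.2cm,right=3.2cm,top=4cm,bottom=4cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\hh}{\mathrm{h}}
\newcommand{\pp}{\mathrm{p}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\allowdisplaybreaks

\begin{document}

\title[Suppression of blow-up in 3D Euler equations]{On the suppression of blow-up in 3D Euler equations by a smooth transport noise}
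\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the incompressible Euler equations on the three dimensional torus with a Stratonovich transport noise and, optionally, an additive noise. We construct one divergence-free vector field, a trigonometric polynomial, such that transport along it by a single Brownian motion has the following effects. (i) For large intensity, with high probability all solutions starting in a given ball of $H^m$, $m\geq3$, remain regular up to any given time. (ii) On this event they are unique among dissipative measure-valued solutions. (iii) In the strong noise limit the dynamics reduces to a family of two dimensional Euler flows. (iv) If the intensity may increase with the norm of the solution, every regular datum has almost surely a global regular solution. There is no viscosity, and the transport noise conserves energy and does not mix. The mechanism is a dispersion which the noise creates through the pressure.
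\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two kinds of ill-posedness are now known for the incompressible Euler equations in three dimensions. Weak solutions are not unique even under an energy inequality, as shown by De Lellis and Sz\'ekelyhidi \cite{DS10}. Classical solutions can break down in finite time. This was proved by Elgindi \cite{El21} for $C^{1,\alpha}$ velocities, and recent preprints establish it for smooth data on $\R^3$ \cite{OAI26} and on the torus \cite{ABC26}.

A central question of stochastic fluid dynamics is whether noise can remove these pathologies. For additive noise, Hofmanov\'a, Zhu and Zhu \cite{HZZ22} introduced dissipative martingale solutions. They proved existence and weak--strong uniqueness, but also non-uniqueness in law for certain irregular data. Hofmanov\'a, Lange and Pappalettera \cite{HLP24} constructed non-unique weak solutions in the presence of a smooth transport noise. For regular data, weak--strong uniqueness leaves one question: can noise keep the classical solution alive?

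For viscous fluids there are positive answers. Flandoli and Luo \cite{FL21} showed that a strong high frequency transport noise acting on the vorticity prevents blow-up in the Navier--Stokes equations with high probability; a deterministic version is in \cite{FHLN22}. Agresti \cite{Ag26} recently proved the corresponding result for transport noise acting on the velocity, and \cite{ABL26} treats transport--stretching noise under a logarithmic hyperdissipation. In these works the noise sends energy to small scales, where viscosity destroys it.

Without viscosity, sending energy to small scales makes the gradients larger, and the known results use other types of noise. Glatt-Holtz and Vicol \cite{GHV14} used a linear multiplicative noise, and Bagnara, Maurelli and Xu \cite{BMX25} a superlinear one. Neither conserves energy. Jiao and Romito \cite{JR26} obtained delayed blow-up for three dimensional fluid models with a modified, so-called pseudo-transport, noise. In two dimensions, Coghi and Maurelli \cite{CM26} restored uniqueness by a transport noise which is rough in space. To the best of our knowledge, it was not known whether a smooth transport noise can postpone the blow-up of three dimensional Euler flows.

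\medskip

We show that it can. We consider on $\T^3$ the system
\begin{equation}\label{el}
\begin{aligned}
\dif u+(u\cdot\nabla)u\,\dif t+\kappa\,(\sigma\cdot\nabla)u\circ\dif W+\nabla\dif P&=G\,\dif B,\\
\dv u&=0.
\end{aligned}
\end{equation}
Here $W$ is a real Brownian motion, $\kappa$ is the intensity and $\sigma$ is a smooth divergence-free vector field. The right hand side is an independent additive noise as in \cite{HZZ22}, and $G=0$ is allowed. The transport term is of the form derived in \cite{MR04} and used in \cite{Ag26,HLP24}. It conserves the kinetic energy pathwise.

A constant $\sigma$ only translates the solution and cannot affect blow-up, cf.\ \cite{FGP10}. Our fields are of the form
\begin{equation}\label{sigma}
\sigma(x)=(g_1(x_3),g_2(x_3),1),
\end{equation}
and can be arbitrarily close to a constant. Their flow is periodic, so nothing is mixed. The key observation is that the pressure turns transport along such a field into a \emph{dispersive} evolution. A scalar transported by \eqref{sigma} oscillates with integer frequencies. For a divergence-free field, the Leray projection shifts the frequencies of one of the two polarizations in a way that depends nonlinearly on the wave vector. We choose $g$ so that this polarization takes part in no resonant triad at all. The other polarization consists of horizontal fields, and these interact only through the two dimensional Euler nonlinearity.

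Our results are as follows. Precise statements are given in the respective sections.

\begin{enumerate}[(i)]
\item {\bf Existence of non-resonant noise:} There are trigonometric polynomials $g$ of degree $20$, as small as we wish, for which all resonant triads are horizontal. We fix one of them. See Theorem~\ref{thm:nr}.
\item {\bf Suppression of blow-up:} Let $m\geq3$ and $R,T,\varepsilon>0$. If $\kappa$ is large, then with probability at least $1-\varepsilon$ all solutions starting in the ball of radius $R$ in $H^m$ remain in $H^m$ on $[0,T]$. For $G=0$, almost surely the lifespan tends to infinity as $\kappa\to\infty$, uniformly on bounded sets of data. This remains true if $W$ is replaced by a fractional Brownian motion or by $W_t=t$. See Theorems~\ref{thm:main} and~\ref{thm:path}.
\item {\bf Uniqueness of dissipative solutions:} On the same event, every dissipative solution in the sense of \cite{HZZ22} agrees with the regular one on $[0,T]$. See Theorems~\ref{thm:ws} and~\ref{thm:main}.
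\item {\bf Strong noise limit:} Up to the unitary group generated by the noise, the solution converges to a frozen field plus a stack of independent two dimensional Euler flows. See Theorem~\ref{thm:path}.
\item {\bf Global solutions:} With a deterministic time dependent intensity, the solutions in (ii) are global with high probability. With an intensity given by a fixed function of the running maximum of $\|u\|_{H^m}$, every datum in $H^m$ has a global solution almost surely. See Theorem~\ref{thm:global}.
\end{enumerate}

The averaging argument behind (ii) belongs to the theory of fast singular limits, see Schochet \cite{Sc94}. Its closest antecedent is the long time existence theorem of Babin, Mahalov and Nicolaenko \cite{BMN97} for rapidly rotating fluids. From there we take the strategy of removing resonances by a generic parameter and of continuing the solution by means of a globally regular limit system. The layered system in (iv) also appears in the low Froude number limit of Embid and Majda \cite{EM98}. Averaging a dispersive equation by an irregular path goes back to Debussche and Tsutsumi \cite{DT11} and Chouk and Gubinelli \cite{CG15}. In all these works the equation contains a dispersive term from the outset. The new points here are that a pure transport term generates dispersion, that it has conserved norms equivalent to the Sobolev norms, and that its resonances can be removed. The last point requires an expansion of the spectrum to third order.

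Let us also say what is not proved. For constant intensity the time horizon is arbitrary but finite, and we give no estimate for the intensity that is needed. The field $\sigma$ has the special form \eqref{sigma}. Our argument does not apply to the transport--stretching noise of \cite{Ho15}.

\section{Notations}

\subsection{Function spaces}

We write $a\lesssim b$ if $a\leq Cb$ for a constant $C$, which may depend on $\sigma$ and on the regularity indices, and $a\simeq b$ if $a\lesssim b\lesssim a$. The torus $\T^3=(\R/2\pi\Z)^3$ carries the normalized Lebesgue measure. Points are written as $x=(x_h,x_3)$, and $\nabla_h$, $\dv_h$, $\Delta_h$ act on $x_h\in\T^2$. Wave vectors are written as $\xi=(\eta,n)\in\Z^2\times\Z$.

For $s\geq0$, $H^s$ is the Sobolev space of divergence-free vector fields with zero mean. We put $H=H^0$, with norm $\|\cdot\|$ and inner product $\langle\cdot,\cdot\rangle$, and complexify these spaces when we expand in eigenfunctions. The Leray projection is $\PP$, and
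$$
Q(u,v):=\PP(u\cdot\nabla v).
$$
We write $C_TE=C([0,T];E)$, and $C^{1/4}_TE$ for the H\"older space with its full norm. We use the embeddings $H^k\subset C^{k-2,1/2}$ for integers $k\geq2$ and $H^s\subset C^1$ for $s>5/2$. We also use the Moser inequalities, see \cite{MB02}: for functions $a,b$ and $|\gamma|\leq k$,
\begin{equation}\label{moser}
\begin{aligned}
\|ab\|_{H^k}&\lesssim\|a\|_{L^\infty}\|b\|_{H^k}+\|a\|_{H^k}\|b\|_{L^\infty},\\
\|[\partial^\gamma,a]b\|_{L^2}&\lesssim\|\nabla a\|_{L^\infty}\|b\|_{H^{k-1}}+\|a\|_{H^k}\|b\|_{L^\infty}.
\end{aligned}
\end{equation}

A field $u\in H$ is called \emph{horizontal} if $u_3=0$. In this case $\dv_hu=0$. The orthogonal complement in $H$ of the horizontal fields consists of the \emph{poloidal} fields, and we write $u=u^\hh+u^\pp$. Fourier modes with $\eta=0$ are horizontal. For $\eta\neq0$, the horizontal mode points along $\eta^\perp$ and the poloidal mode along the unit vector
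\begin{equation}\label{pol}
p_\xi=\frac1{|\xi|}\Big(-\frac{n\eta}{|\eta|},|\eta|\Big).
\end{equation}
In particular, $u\mapsto u^\hh$ is an orthogonal projection in every $H^s$.

\subsection{Noise}

We fix an integer $m\geq3$. On a stochastic basis $(\Omega,\mathcal F,(\mathcal F_t)_{t\geq0},\mathbf P)$ satisfying the usual conditions, let $W$ be a real Brownian motion and $B$ an independent cylindrical Wiener process on a Hilbert space $U$. We assume throughout:

\smallskip
(G) The operator $G:U\to H^{m+1}$ is Hilbert--Schmidt.

(S) $\sigma(x)=(g(x_3),1)$, where $g\in C^\infty(\T;\R^2)$ has zero mean.
\smallskip

We let $F$ be a periodic primitive of $g$ and put
$$
Lu:=\PP(\sigma\cdot\nabla u).
$$
The intensity $\kappa$ is a constant, except in Section~\ref{s:global}, where it is an adapted, piecewise constant and locally bounded process. Sections~\ref{s:class} and~\ref{s:local} cover both cases.

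\section{Class of solutions}\label{s:class}

\subsection{Preliminary discussion}

Since there is only one transport field, the noise can be removed by conjugation with the group generated by $L$. We first show that this group is bounded in Sobolev spaces for all values of its parameter. The reason is that the three operators $\partial_1,\partial_2,L$ commute and together control the full gradient. For $\gamma\in\mathbb N_0^3$ and $k\in\mathbb N_0$ we put
$$
D^\gamma:=\partial_1^{\gamma_1}\partial_2^{\gamma_2}L^{\gamma_3},\qquad
\langle u,v\rangle_k:=\sum_{|\gamma|\leq k}\langle D^\gamma u,D^\gamma v\rangle,\qquad\|u\|_k^2:=\langle u,u\rangle_k.
$$

\begin{lemma}\label{lem:group}
\begin{enumerate}[(a)]
\item There is an orthonormal basis $(\phi_j)$ of $H$ consisting of smooth fields, each horizontal or poloidal, such that
$$
\nabla_h\phi_j=\ii\eta_j\phi_j,\qquad L\phi_j=\ii\lambda_j\phi_j,\qquad(\eta_j,\lambda_j)\in\Z^2\times\R.
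$$
For every $N$, only finitely many $j$ satisfy $|\eta_j|+|\lambda_j|\leq N$. The pairs $(\eta_j,\lambda_j)$ of the horizontal $\phi_j$ form the set $\Sigma^\hh=\Z^3\setminus\{0\}$. Those of the poloidal $\phi_j$ form a set $\Sigma^\pp=-\Sigma^\pp$.
\item The norms $\|\cdot\|_k$ and $\|\cdot\|_{H^k}$ are equivalent. The operators $S(w)$, $w\in\R$, defined by $S(w)\phi_j=e^{-\ii\lambda_jw}\phi_j$, form a strongly continuous group of isometries for every $\|\cdot\|_k$. They are bounded on $H^s$, $s\geq0$, uniformly in $w$.
\item If $u$ is horizontal, then
\begin{equation}\label{flow}
(S(w)u)(x)=u\big(x_h-F(x_3)+F(x_3-w),\,x_3-w\big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
On fields of the form $e^{\ii\eta\cdot x_h}\hat u(x_3)$ we have $\sigma\cdot\nabla=\partial_3+\ii\eta\cdot g(x_3)$. For $\eta=0$ this gives $L=\partial_3$. For $\eta\neq0$, both this scalar operator and $\PP$ preserve the splitting of $\mathbb C^3$ into the line spanned by $\eta^\perp$ and its orthogonal complement. Hence $L$ preserves the horizontal and the poloidal fields with horizontal frequency $\eta$. On each of these spaces, $-\ii L$ is the sum of $-\ii\partial_3$ and a bounded symmetric operator, so it is self-adjoint with compact resolvent. Its eigenfunctions are smooth, by iteration of
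\begin{equation}\label{d3}
\partial_3u=Lu-\PP(g\cdot\nabla_hu).
\end{equation}
Complex conjugation shows $\Sigma^\pp=-\Sigma^\pp$. If $u$ is horizontal, then $\sigma\cdot\nabla u$ is horizontal and divergence-free, so that $Lu=\sigma\cdot\nabla u$. This gives \eqref{flow}. For $\eta\neq0$ it also shows that the horizontal eigenfunctions are the multiples of $\eta^\perp e^{\ii\eta\cdot(x_h-F(x_3))+\ii nx_3}$, with $\lambda=n\in\Z$. We have proved (a) and (c).

Clearly $\|u\|_k\lesssim\|u\|_{H^k}$. By \eqref{d3},
$$
\|u\|_{H^{k+1}}\lesssim\|u\|_{H^k}+\|\nabla_hu\|_{H^k}+\|Lu\|_{H^k},
$$
and the converse bound follows by induction. Writing $u_j=\langle u,\phi_j\rangle$, Parseval's identity gives
\begin{equation}\label{parseval}
\langle u,v\rangle_k=\sum_j\rho_{k,j}u_j\overline{v_j},\qquad\rho_{k,j}\simeq(1+|\eta_j|^2+\lambda_j^2)^k.
\end{equation}
This proves (b) for integer indices. The other indices follow by interpolation.
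\end{proof}

We denote by $\Pi_N$ the projection onto the span of the $\phi_j$ with $|\eta_j|+|\lambda_j|\leq N$. It maps real fields to real fields, commutes with $S(w)$ and with $u\mapsto u^\hh$, and is orthogonal for every $\langle\cdot,\cdot\rangle_k$. Moreover, $\Pi_Nu\to u$ in $H^k$ for $u\in H^k$.

The classical energy estimate for the Euler equations also holds in the new norms.

\begin{lemma}\label{lem:energy}
For smooth real $u,\zeta\in H$,
$$
|\langle Q(u,u),u\rangle_m|\lesssim\|\nabla u\|_{L^\infty}\|u\|_m^2,\qquad
|\langle Q(u,u),\zeta\rangle_m|\lesssim\|\nabla u\|_{L^\infty}\|u\|_m\|\zeta\|_{m+1}.
$$
\end{lemma}

\begin{proof}
Put $\mathsf a=\|\nabla u\|_{L^\infty}\|u\|_m$. Since $u$ has zero mean, \eqref{moser} gives
\begin{equation}\label{Qbound}
\|Q(u,u)\|_{H^{m-1}}\lesssim\|u\otimes u\|_{H^m}\lesssim\mathsf a.
\end{equation}
Together with \eqref{parseval}, this yields the second bound.

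For divergence-free $v$ we have $\dv(\sigma\cdot\nabla v)=\dv(v\cdot\nabla\sigma)$, hence
$$
Lv=\sigma\cdot\nabla v-\nabla\Delta^{-1}\dv(v\cdot\nabla\sigma).
$$
The last term is of order zero in $v$. By induction, for $|\gamma|\leq m$ we have $D^\gamma=\tilde D^\gamma+E_\gamma$ on divergence-free fields. Here $\tilde D^\gamma=\partial_1^{\gamma_1}\partial_2^{\gamma_2}(\sigma\cdot\nabla)^{\gamma_3}$ is a scalar differential operator with smooth coefficients, and $\|E_\gamma v\|_{H^l}\lesssim\|v\|_{H^{m-1+l}}$ for $l=0,1$. Write $Q(u,u)=u\cdot\nabla u+\nabla P$, where $-\Delta P=\sum_{i,k}\partial_iu_k\partial_ku_i$. Then
$$
D^\gamma Q(u,u)-u\cdot\nabla D^\gamma u=E_\gamma Q(u,u)+\tilde D^\gamma\nabla P+[\tilde D^\gamma,u\cdot\nabla]u-u\cdot\nabla E_\gamma u.
$$
Each term on the right is bounded in $L^2$ by a multiple of $\mathsf a$. For the first this is \eqref{Qbound}, for the second and third it follows from \eqref{moser}, and for the last it follows from the bound on $E_\gamma$. Since $\langle u\cdot\nabla D^\gamma u,D^\gamma u\rangle=0$, the first bound follows.
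\end{proof}

\subsection{Strong solutions}

\begin{definition}
Let $u_0\in H^m$ and let $\tau$ be a stopping time. A strong solution to \eqref{el} on $[0,\tau)$ is an adapted process $u$ with paths in $C([0,\tau);H^m)$ such that $u(0)=u_0$ and, in $H^{m-2}$,
\begin{equation}\label{ito}
\dif u+Q(u,u)\,\dif t+\kappa Lu\,\dif W=\tfrac12\kappa^2L^2u\,\dif t+G\,\dif B.
\end{equation}
\end{definition}

Let us put
\begin{equation}\label{wZ}
w(t)=\int_0^t\kappa\,\dif W,\qquad Z(t)=\int_0^tS(-w(s))G\,\dif B(s),
\end{equation}
and $Q_w(a,b):=S(-w)Q(S(w)a,S(w)b)$. By Lemma~\ref{lem:group} and (G), $Z$ has continuous paths in $H^{m+1}$. It\^o's formula for the scalar processes $e^{\ii\lambda_jw}u_j$ shows that \eqref{ito} is equivalent to
\begin{equation}\label{path}
u(t)=S(w(t))v(t),\qquad v(t)=u_0-\int_0^tQ_{w(s)}(v(s),v(s))\,\dif s+Z(t).
\end{equation}
This system makes sense for arbitrary continuous paths $w$ and $Z$ starting at zero. We study it pathwise, which defines the solutions for all initial values simultaneously.

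\subsection{Dissipative solutions}

For $\kappa=0$, the following is the notion of dissipative probabilistically weak solution without initial energy jump from \cite{HZZ22}, written on a general stochastic basis.

\begin{definition}\label{def:diss}
A dissipative solution to \eqref{el} with initial value $u_0$ is an adapted process $\tilde u$ with weakly continuous paths in $H$ and $\tilde u(0)=u_0$, together with a progressively measurable process $\mathfrak N$ of positive semidefinite matrix valued measures on $\T^3$, such that $\mathfrak R:=\tilde u\otimes\tilde u+\mathfrak N$ satisfies the following.

\emph{(D1)} For every smooth $\phi\in H$,
$$
\dif\langle\tilde u,\phi\rangle=\Big(\int_{\T^3}\nabla\phi:\dif\mathfrak R+\tfrac12\kappa^2\langle\tilde u,L^2\phi\rangle\Big)\dif t+\kappa\langle\tilde u,L\phi\rangle\,\dif W+\langle G\,\dif B,\phi\rangle.
$$

\emph{(D2)} Almost surely, for a.e.\ $t\geq0$,
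$$
\int_{\T^3}\dif\tr\mathfrak R(t)\leq z(t):=\|u_0\|^2+2\int_0^t\langle\tilde u,G\,\dif B\rangle+t\|G\|^2_{L_2(U,H)}.
$$
\end{definition}

\section{Local existence and weak--strong uniqueness}\label{s:local}

\subsection{Local existence}

The point of the next result is that its constants do not depend on $w$.

\begin{proposition}\label{prop:local}
Let $u_0\in H^m$, $w\in C([0,\infty))$ and $Z\in C([0,\infty);H^{m+1})$, with $w(0)=0$ and $Z(0)=0$. Then \eqref{path} has a unique maximal solution $u\in C([0,\tau);H^m)$. If $\tau<\infty$, then $\|u(t)\|_m\to\infty$ as $t\uparrow\tau$. There is a constant $C_0=C_0(\sigma,m)$ such that, if $\|u_0\|_m\leq R$ and $\sup_{t\leq T}\|Z(t)\|_{m+1}\leq R$, then
\begin{equation}\label{bkm}
\|u(t)\|_m\leq2R\exp\Big(C_0\int_0^t\|\nabla u(s)\|_{L^\infty}\dif s\Big),\qquad t\leq T,\ t<\tau.
\end{equation}
\end{proposition}

\begin{proof}
Consider the ordinary differential equation
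$$
\dot y^N=-\Pi_NQ_w(v^N,v^N),\qquad v^N=y^N+\Pi_NZ,\qquad y^N(0)=\Pi_Nu_0,
$$
and put $u^N=S(w)v^N$. Since $S(w)$ is an isometry,
$$
\tfrac12\tfrac{\dif}{\dif t}\|y^N\|_m^2=-\big\langle Q(u^N,u^N),u^N-S(w)\Pi_NZ\big\rangle_m.
$$
Lemma~\ref{lem:energy} therefore gives, on $[0,T]$,
\begin{equation}\label{loggrowth}
\Big|\frac{\dif}{\dif t}\log\big(\|y^N\|_m^2+R^2\big)\Big|\leq2C_0\|\nabla u^N\|_{L^\infty}\lesssim\|y^N\|_m+R.
\end{equation}
Thus $y^N$ is bounded in $H^m$ on a time interval of length $c/R$. By \eqref{Qbound} it is uniformly Lipschitz in $H^{m-1}$ there. By the Arzel\`a--Ascoli theorem a subsequence converges, uniformly in time, in $H^s$ for all $s<m$. The limit $y$ gives a solution $v=y+Z$ which is bounded and weakly continuous in $H^m$. Two such solutions satisfy
$$
\tfrac{\dif}{\dif t}\|v-v'\|^2\leq2\|\nabla u\|_{L^\infty}\|v-v'\|^2,
$$
so the solution is unique and the whole sequence converges.

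We have $\nabla u^N\to\nabla u$ uniformly. By weak lower semicontinuity, the upper bound obtained by integrating the first inequality in \eqref{loggrowth} from the initial time passes to the limit. The construction can be restarted at any time, forward or backward. By uniqueness we obtain, for $s<t$,
$$
\Big|\log\frac{\|y(t)\|_m^2+R^2}{\|y(s)\|_m^2+R^2}\Big|\leq2C_0\int_s^t\|\nabla u\|_{L^\infty}\dif r.
$$
This shows that $\|y\|_m$ is continuous, hence $u$ is continuous in $H^m$. It also gives \eqref{bkm}. Finally, a solution can be continued from time $s$ for a time $c/(\|y(s)\|_m+R)$, which proves the blow-up criterion.
\end{proof}

The solution on $[0,t]$ depends only on the restriction of $(w,Z)$ to $[0,t]$. It does so measurably, being obtained from limits of Galerkin approximations. Hence for the paths \eqref{wZ} the lifespan $\tau$ is a stopping time and $u$ is the unique maximal strong solution. If $u_0$ and $G$ have higher regularity, then \eqref{bkm} with larger $m$ shows that the regularity persists up to the same time $\tau$. In particular, smooth data and noise give solutions which are smooth in space.

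\subsection{Weak--strong uniqueness}

We adapt the relative energy argument of \cite{HZZ22}.

\begin{theorem}\label{thm:ws}
Let $u$ be the maximal strong solution with initial value $u_0\in H^m$. Let $\tilde u$ be a dissipative solution with the same initial value, driven by the same $\kappa$, $W$ and $B$. Then almost surely $\tilde u=u$ on $[0,\tau)$.
\end{theorem}

\begin{proof}
Apply It\^o's formula to $\tilde u_j\overline{u_j}$, using (D1) with $\phi=\phi_j$. The terms containing $\kappa$ cancel, because the transport noise rotates $\tilde u_j$ and $u_j$ by the same phase. Summation over $|\eta_j|+|\lambda_j|\leq N$ gives
\begin{align*}
\dif\langle\tilde u,\Pi_Nu\rangle={}&\Big(\int_{\T^3}\nabla\Pi_Nu:\dif\mathfrak R-\langle\tilde u,\Pi_NQ(u,u)\rangle+\|\Pi_NG\|^2_{L_2(U,H)}\Big)\dif t\\
&+\langle\Pi_N(\tilde u+u),G\,\dif B\rangle.
\end{align*}
Since $\Pi_Nu\to u$ in $H^m\subset C^1$, locally uniformly on $[0,\tau)$, we may let $N\to\infty$. The same computation with $\tilde u=u$ gives
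$$
\dif\|u\|^2=2\langle u,G\,\dif B\rangle+\|G\|^2_{L_2(U,H)}\dif t.
$$
Put $\mathcal E=z-2\langle\tilde u,u\rangle+\|u\|^2$. All terms containing $G$ cancel in $\dif\mathcal E$, and we obtain
$$
\mathcal E(t)=-2\int_0^t\int_{\T^3}\nabla u:\big(\dif\mathfrak N+(\tilde u-u)\otimes(\tilde u-u)\,\dif x\big)\dif s.
$$
By (D2), $\|\tilde u-u\|^2+\int\dif\tr\mathfrak N\leq\mathcal E$ for a.e.\ time. Hence $\mathcal E(t)\lesssim\int_0^t\|\nabla u\|_{L^\infty}\mathcal E\,\dif s$, and Gronwall's lemma gives $\mathcal E=0$ on $[0,\tau)$.
\end{proof}

\section{Non-resonant vector fields}\label{s:nr}

In this section we construct the noise. The property we need is the following.

\begin{definition}\label{def:nr}
A field $\sigma$ satisfying \emph{(S)} is non-resonant if there are no three points of $\Sigma^\hh\cup\Sigma^\pp$, not necessarily distinct, whose sum is zero and at least one of which lies in $\Sigma^\pp$.
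\end{definition}

\begin{theorem}\label{thm:nr}
Let $\beta,f_1,\dots,f_{20}$ be real numbers which are algebraically independent over $\mathbb Q$, and let $f(x_3)=2\sum_{k=1}^{20}f_k\cos(kx_3)$. Then
$$
\sigma_\theta(x)=\big(\theta f(x_3),\,\theta\beta f(x_3),\,1\big)
$$
is non-resonant for all but countably many $\theta\in\R$.
\end{theorem}

The assumption holds for Lebesgue almost every choice of the $21$ numbers. By the Lindemann--Weierstrass theorem, one may take $e^{\sqrt p}$ for $21$ distinct primes $p$.

\begin{proof}
\emph{Step 1: Analytic eigenvalue branches.} Put $b=(1,\beta)$. Fix $\eta\neq0$ and write $r=|\eta|$, $d_n=r^2+n^2$ and $p_n=p_{(\eta,n)}$. By \eqref{pol},
\begin{equation}\label{pp}
p_n\cdot p_{n'}=\frac{r^2+nn'}{\sqrt{d_nd_{n'}}},\qquad1-(p_n\cdot p_{n'})^2=\frac{r^2(n-n')^2}{d_nd_{n'}}.
\end{equation}
The fields $p_ne^{\ii(\eta\cdot x_h+nx_3)}$, $n\in\Z$, form an orthonormal basis of the poloidal fields with horizontal frequency $\eta$. In this basis $-\ii L$ has the matrix
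$$
n\,\delta_{nn'}+\theta(b\cdot\eta)V_{nn'},\qquad V_{nn'}=f_{|n-n'|}\,p_n\cdot p_{n'},
$$
where $f_0=0$ and $f_k=0$ for $k>20$. The operator $V$ is bounded and symmetric. So this is a self-adjoint holomorphic family of type (A) with compact resolvent. By Rellich's theorem \cite[Theorem VII.3.9]{Ka95}, all its eigenvalues are given by functions which are real analytic in $\theta\in\R$. At $\theta=0$ the eigenvalues are the integers, and they are simple. We therefore label the branches as $\lambda_\xi(\theta)$, with $\xi=(\eta,n)$ and $\lambda_\xi(0)=n$.

Since $V$ has zero diagonal, the Rayleigh--Schr\"odinger formulas give
\begin{equation}\label{RS}
\lambda_\xi(\theta)=n+\theta^2(b\cdot\eta)^2A_\xi+\theta^3(b\cdot\eta)^3C_\xi+O(\theta^4),
\end{equation}
$$
A_\xi=-\sum_{j\neq0}\frac{V_{n,n+j}^2}{j},\qquad C_\xi=\sum_{j,l\neq0}\frac{V_{n,n+j}V_{n+j,n+l}V_{n+l,n}}{jl}.
$$
By \eqref{pp}, $A_\xi$ and $C_\xi$ are polynomials in $f_1,\dots,f_{20}$ with rational coefficients.

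\emph{Step 2: Computation of the coefficients.} Put $d=d_n=|\xi|^2$ and
$$
q_\xi(s)=(s+d)^2-4n^2s,\qquad\text{so that}\quad q_\xi(k^2)=d_{n+k}d_{n-k}.
$$
By \eqref{pp}, the coefficient of $f_k^2$ in $A_\xi$ is
\begin{equation}\label{a}
\frac{r^2k}{d}\Big(\frac1{d_{n+k}}-\frac1{d_{n-k}}\Big)=-4k^2a_\xi(k^2),\qquad a_\xi(s):=\frac{nr^2}{d\,q_\xi(s)}.
\end{equation}

Let $1\leq k\leq10$. The monomial $f_k^2f_{2k}$ in $C_\xi$ comes from the six pairs
$$
(j,l)=\pm(k,2k),\quad\pm(2k,k),\quad\pm(k,-k).
$$
Its coefficient is therefore $k^{-2}\big(\Gamma(n+k)+\Gamma(n-k)-2\Gamma(n)\big)$, where
$$
\Gamma(l):=(p_{l-k}\cdot p_l)(p_l\cdot p_{l+k})(p_{l+k}\cdot p_{l-k})
=\frac{(d_l^2-l^2k^2)(d_l-k^2)}{d_{l-k}d_ld_{l+k}}
=1-\frac{r^2k^2(3d_l+k^2)}{d_{l-k}d_ld_{l+k}}.
$$
Thus the coefficient equals
$$
\frac{r^2}{d}\Big(\frac{2(3d+k^2)}{d_{n+k}d_{n-k}}-\frac{3d_{n+k}+k^2}{d_{n+k}d_{n+2k}}-\frac{3d_{n-k}+k^2}{d_{n-k}d_{n-2k}}\Big).
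$$
With $s=k^2$, the common denominator in the bracket is $q_\xi(s)q_\xi(4s)$. The first fraction then has the numerator
$$
2\big(3d^3+25d^2s+56ds^2+16s^3-n^2s(48d+16s)\big),
$$
and the sum of the other two has the numerator
$$
2\big(3d^3+19d^2s+32ds^2+16s^3-n^2s(12d+40s)\big).
$$
Hence the coefficient of $f_k^2f_{2k}$ in $C_\xi$ is
\begin{equation}\label{c}
12k^2c_\xi(k^2),\qquad c_\xi(s):=\frac{r^2\big(4(d+n^2)s+d(d-6n^2)\big)}{d\,q_\xi(s)\,q_\xi(4s)}.
\end{equation}

\emph{Step 3: Reduction to two identities.} Suppose that $\sigma_\theta$ is not non-resonant. Then there are $\xi^i=(\eta^i,n_i)\in\Z^3\setminus\{0\}$, $i=1,2,3$, and a non-empty set $J\subset\{1,2,3\}$ such that $\eta^i\neq0$ for $i\in J$, $\eta^1+\eta^2+\eta^3=0$, and
$$
\Lambda(\theta):=\sum_{i\in J}\lambda_{\xi^i}(\theta)+\sum_{i\notin J}n_i=0.
$$
There are countably many such configurations, and each $\Lambda$ is real analytic on $\R$. It therefore suffices to show that no $\Lambda$ vanishes identically.

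Assume that $\Lambda\equiv0$. Taking $\theta=0$ gives $\xi^1+\xi^2+\xi^3=0$. The coefficients of $\theta^2$ and $\theta^3$ in $\Lambda$ are rational polynomials evaluated at $\beta,f_1,\dots,f_{20}$. By algebraic independence they vanish as polynomials. By \eqref{RS}, \eqref{a}, \eqref{c} and homogeneity in $b$, it follows that for \emph{all} $b\in\R^2$ and for $s=1^2,\dots,10^2$,
\begin{equation}\label{ids}
\sum_{i\in J}(b\cdot\eta^i)^2a_{\xi^i}(s)=0,\qquad\sum_{i\in J}(b\cdot\eta^i)^3c_{\xi^i}(s)=0.
\end{equation}
After clearing denominators, these are polynomial equations in $s$ of degree at most $4$ and $9$, respectively. Having ten roots, they hold identically in $s$. We multiply the second one by $4s^3$ and let $s\to\infty$ to obtain
\begin{equation}\label{cubic}
\sum_{i\in J}(b\cdot\eta^i)^3|\eta^i|^2\Big(1+\frac{n_i^2}{|\xi^i|^2}\Big)=0\qquad\text{for all }b\in\R^2.
\end{equation}

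\emph{Step 4: Some poloidal mode has $n_i\neq0$.} Assume that $J'=\{i\in J:n_i\neq0\}$ is non-empty. For $i\in J\setminus J'$ we have $a_{\xi^i}=0$. For $i\in J'$, the function $a_{\xi^i}$ has exactly two poles, $(n_i\pm\ii|\eta^i|)^2$, and they determine $(|n_i|,|\eta^i|)$. Choose $b$ with $b\cdot\eta^i\neq0$ for all $i\in J$. The first identity in \eqref{ids} shows that each index in $J'$ shares its pair $(|n_i|,|\eta^i|)$ with another index in $J'$.

Thus $|J'|\neq1$. If $|J'|=3$, then three non-zero integers of equal modulus sum to zero, which is impossible. So we may assume $J'=\{1,2\}$, and the identity becomes
$$
n_1(b\cdot\eta^1)^2+n_2(b\cdot\eta^2)^2=0\qquad\text{for all }b\in\R^2.
$$
It follows that $n_2=-n_1$ and $\eta^2=\pm\eta^1$. The minus sign would give $\xi^3=0$. Hence
$$
\xi^1=(\eta,n),\qquad\xi^2=(\eta,-n),\qquad\xi^3=(-2\eta,0).
$$
Now \eqref{cubic} says that $2(1+n^2/|\xi^1|^2)$ equals $32$ if $3\in J$, and equals $0$ otherwise. This number lies between $2$ and $4$, a contradiction.

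\emph{Step 5: All poloidal modes have $n_i=0$.} In this case \eqref{cubic} reads
$$
\sum_{i\in J}|\eta^i|^2(b\cdot\eta^i)^3=0\qquad\text{for all }b\in\R^2.
$$
This is impossible if $|J|=1$. If $J=\{1,2\}$, it gives $|\eta^1|^{2/3}\eta^1=-|\eta^2|^{2/3}\eta^2$. Then $\eta^1=-\eta^2$ and $\xi^3=0$, which is excluded.

Let $|J|=3$. Suppose first that the $\eta^i$ are not collinear. Taking $b\perp\eta^3$ and then $b\perp\eta^2$ shows $|\eta^1|=|\eta^2|=|\eta^3|$. Since $\sum_i\eta^i=0$, we get $0=\sum_i(b\cdot\eta^i)^3=3\prod_i(b\cdot\eta^i)$ for all $b$, which is false. Suppose finally that $\eta^i=t_ie$ for a unit vector $e$. Then $\sum_it_i=0$ and all $t_i\neq0$. Taking $b=e$ we obtain
$$
0=\sum_it_i^5=\tfrac52\,t_1t_2t_3\sum_it_i^2\neq0.
$$
This contradiction completes the proof.
\end{proof}

\begin{remark}
The flow of $\sigma_\theta$ at time $w$ is $x\mapsto(x_h+F(x_3+w)-F(x_3),x_3+w)$. It differs from a rigid translation by $O(\theta)$ in every $C^k$, uniformly in $w$. Thus the deformation caused by the noise can be made arbitrarily small, uniformly in time and in the intensity. The shift of the eigenvalues in \eqref{RS} is due to the pressure alone: if the factors $p_n\cdot p_{n'}$ are replaced by $1$, the spectrum is $\Z$ for every $\theta$.
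\end{remark}

\section{Suppression of blow-up}\label{s:main}

From now on $\sigma$ is a fixed non-resonant field. Our main result reads as follows.

\begin{theorem}\label{thm:main}
Let $m\geq3$ and suppose that \emph{(G)} holds. For all $R,T>0$ and $\varepsilon\in(0,1)$ there are $M,\kappa_0<\infty$ with the following property. For every constant $\kappa\geq\kappa_0$ there is an event $\Omega_\kappa$, determined by $W$ and $B$ on $[0,T]$, such that $\mathbf P(\Omega_\kappa)\geq1-\varepsilon$ and on $\Omega_\kappa$
$$
\tau>T\quad\text{and}\quad\sup_{t\leq T}\|u(t)\|_m\leq M\qquad\text{for all }u_0\in H^m\text{ with }\|u_0\|_m\leq R.
$$
For each such $u_0$, every dissipative solution agrees with $u$ on $[0,T]$ almost surely on $\Omega_\kappa$. The laws on $[0,T]$ of any two dissipative solutions starting from $u_0$, possibly defined on different stochastic bases, differ by at most $\varepsilon$ on every measurable set.
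\end{theorem}

Without additive noise we have a pathwise statement, which also identifies the limit. The limit is described by the \emph{layered Euler system} for a horizontal field $\bar v(t,x_h,x_3)$,
\begin{equation}\label{layer}
\partial_t\bar v+\bar v\cdot\nabla_h\bar v+\nabla_hq=0,\qquad\dv_h\bar v=0,\qquad\bar v(0)=u_0^\hh,
\end{equation}
in which $x_3$ is only a parameter.

\begin{theorem}\label{thm:path}
Let $X$ be a continuous real path with $X(0)=0$. Assume that for every $T$ the image under $X$ of the Lebesgue measure on $[0,T]$ is absolutely continuous. Let $u^\kappa$ be the solution of \eqref{path} with $w=\kappa X$ and $Z=0$, and let $\tau^\kappa$ be its lifespan. Then for all $R,T>0$ and $0\leq s<m$, as $\kappa\to\infty$,
$$
\inf_{\|u_0\|_m\leq R}\tau^\kappa\to\infty,\qquad
\sup_{\|u_0\|_m\leq R}\ \sup_{t\leq T}\big\|u^\kappa(t)-S(\kappa X(t))\big(\bar v(t)+u_0^\pp\big)\big\|_{H^s}\to0.
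$$
\end{theorem}

The assumption on $X$ means that it has a local time. It holds for almost every path of a Brownian or fractional Brownian motion, see \cite{GH80}. It also holds for $X(t)=t$, in which case $u^\kappa$ solves the deterministic equation $\partial_tu+(u+\kappa\sigma)\cdot\nabla u+\nabla P=0$.

\begin{remark}
Let $u_0$ be a smooth periodic datum whose Euler solution blows up, as constructed in \cite{ABC26}. By Galilean invariance we may take it with zero mean. Let $G=0$ and $\sigma=\sigma_\theta$. For $\theta=0$ the noise is a translation, and the blow-up occurs at the same time for every $\kappa$. For all but countably many $\theta$, however small, the lifespan tends to infinity almost surely as $\kappa\to\infty$. The result of \cite{ABC26} is used only in this remark.
\end{remark}

Both theorems follow from a deterministic statement, Proposition~\ref{prop:core} below.

\subsection{Averaging of the nonlinearity}

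Let $\omega_1,\omega_2,\dots$ enumerate the non-zero numbers of the form $\lambda_j+\lambda_k-\lambda_l$. For a continuous path $w$ we put
$$
\osc_T(w):=\sum_{\ell\geq1}2^{-\ell}\sup_{t\leq T}\Big|\int_0^te^{-\ii\omega_\ell w(s)}\dif s\Big|.
$$
We say that $(u_0,Z)$ is \emph{$R$-bounded} if $\|u_0\|_m\leq R$, $Z(0)=0$ and $\|Z\|_{C^{1/4}_TH^{m+1}}\leq R$, where $H^{m+1}$ carries the norm $\|\cdot\|_{m+1}$.

\begin{lemma}\label{lem:avg}
Let $(u_0^n,Z^n)$ be $R$-bounded and let $\osc_T(w^n)\to0$. Suppose that the corresponding solutions $v^n$ of \eqref{path} exist on $[0,t_n]$, where $t_n\leq T$, and that $\|v^n(t)\|_m\leq M$ there. Then along a subsequence $t_n\to t_*$ and, for every $s<m$,
$$
u_0^n\to u_0\ \text{ in }H^s,\qquad Z^n\to Z,\quad v^n(\cdot\wedge t_n)\to v\ \text{ in }C_TH^s.
$$
The pair $(u_0,Z)$ is $R$-bounded, $\|v\|_m\leq M$, $v$ is constant on $[t_*,T]$, and for $t\leq t_*$
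\begin{equation}\label{limit}
v^\pp(t)=u_0^\pp+Z^\pp(t),\qquad v^\hh(t)=u_0^\hh-\int_0^tQ(v^\hh,v^\hh)^\hh\,\dif s+Z^\hh(t).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Qbound}, $v^n-Z^n$ is Lipschitz in time with values in $H^{m-1}$, uniformly in $n$. The convergences and the bounds thus follow from the Arzel\`a--Ascoli theorem and weak lower semicontinuity.

Fix $l$ and $t<t_*$. We have to find the limit of
$$
I_n=\int_0^t\big\langle Q_{w^n(s)}(v^n,v^n),\phi_l\big\rangle\,\dif s.
$$
Since $S(w)\phi_l$ is a multiple of $\phi_l$ of modulus one, integration by parts gives
$$
|\langle Q_w(a,b),\phi_l\rangle|\lesssim\|\nabla\phi_l\|_{L^\infty}\|a\|\|b\|
$$
uniformly in $w$. Hence we may replace $v^n$ by $\Pi_Nv$ in $I_n$, with an error which tends to zero as first $n\to\infty$ and then $N\to\infty$. The new integral is the finite sum
$$
\sum_{j,k}q_{jkl}\int_0^te^{-\ii(\lambda_j+\lambda_k-\lambda_l)w^n(s)}v_j(s)v_k(s)\,\dif s,\qquad q_{jkl}=\langle Q(\phi_j,\phi_k),\phi_l\rangle.
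$$
The function $v_jv_k$ is a uniform limit of step functions, and $\osc_T(w^n)\to0$. So the terms with $\lambda_j+\lambda_k\neq\lambda_l$ tend to zero. Moreover, $q_{jkl}=0$ unless $\eta_j+\eta_k=\eta_l$. By Definition~\ref{def:nr} and the symmetry of $\Sigma^\hh$ and $\Sigma^\pp$, in the remaining terms $\phi_j,\phi_k,\phi_l$ are all horizontal.

Conversely, let $\phi_j,\phi_k,\phi_l$ be horizontal. By \eqref{flow}, $S(w)$ acts on horizontal fields by shifting the layers $\{x_3=\mathrm{const}\}$ vertically and translating each of them horizontally. It therefore preserves the trilinear form $\int(a\cdot\nabla_hb)\cdot c\,\dif x$. This shows that $q_{jkl}=0$ unless $\lambda_j+\lambda_k=\lambda_l$.

Consequently, the limit of the finite sum is
$$
\int_0^t\big\langle Q(\Pi_Nv^\hh,\Pi_Nv^\hh),\phi_l^\hh\big\rangle\,\dif s.
$$
Letting $N\to\infty$ gives \eqref{limit} for $t<t_*$, and by continuity for $t=t_*$.
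\end{proof}

For horizontal $v$, the field $Q(v,v)^\hh$ is the two dimensional Leray projection of $v\cdot\nabla_hv$ in each layer. So for $Z=0$ the second equation in \eqref{limit} is \eqref{layer}.

\subsection{Continuation of solutions}

\begin{proposition}\label{prop:core}
For all $R,T>0$ there are $M<\infty$ and $\delta>0$ such that the following holds. If $(u_0,Z)$ is $R$-bounded and $\osc_T(w)\leq\delta$, then the solution of \eqref{path} satisfies $\tau>T$ and $\sup_{t\leq T}\|u(t)\|_m\leq M$.
\end{proposition}

\begin{proof}
\emph{Step 1: A bound for the limit system.} Let $v$ be any limit as in Lemma~\ref{lem:avg}. By Lemma~\ref{lem:2d}, $\|\nabla v^\hh\|_{L^\infty}$ is bounded in terms of $R$ and $T$ only. By \eqref{flow}, $\|\nabla S(w)v^\hh\|_{L^\infty}\lesssim\|\nabla v^\hh\|_{L^\infty}$. By \eqref{limit} and Lemma~\ref{lem:group}, $\|\nabla S(w)v^\pp\|_{L^\infty}\lesssim\|v^\pp\|_m\leq2R$. Hence
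\begin{equation}\label{A}
\sup_{w\in\R}\ \sup_{t\leq T}\|\nabla S(w)v(t)\|_{L^\infty}\leq A,
\end{equation}
where $A=A(\sigma,m,R,T)$ does not depend on the constant $M$ in Lemma~\ref{lem:avg}. We now define
$$
M:=4R\exp\big(C_0T(A+1)\big).
$$

\emph{Step 2: Conclusion.} Suppose that no $\delta$ works for this $M$. Then there are $R$-bounded pairs $(u_0^n,Z^n)$ and paths $w^n$ with $\osc_T(w^n)\to0$ for which the conclusion fails. By Proposition~\ref{prop:local}, there is a first time $t_n\leq T$ at which $\|u^n(t_n)\|_m=M$. We apply Lemma~\ref{lem:avg} and fix $s\in(5/2,3)$. By \eqref{A} and Lemma~\ref{lem:group}(b), for $t\leq t_n$ and large $n$ in the subsequence,
$$
\|\nabla u^n(t)\|_{L^\infty}\leq\|\nabla S(w^n(t))v(t)\|_{L^\infty}+C\|v^n(t)-v(t)\|_{H^s}\leq A+1.
$$
Now \eqref{bkm} gives $\|u^n(t_n)\|_m\leq M/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:path}]
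For $t\leq T$ and $\omega\neq0$, the integral $\int_0^te^{-\ii\omega\kappa X(s)}\dif s$ is the Fourier transform of an integrable density, evaluated at $\omega\kappa$. It tends to zero by the Riemann--Lebesgue lemma. The convergence is uniform in $t\leq T$, because these functions are $1$-Lipschitz in $t$. By dominated convergence,
\begin{equation}\label{RL}
\osc_T(\kappa X)\to0\qquad\text{as }\kappa\to\infty.
\end{equation}
The first claim follows from Proposition~\ref{prop:core}.

Lemma~\ref{lem:avg}, applied with a fixed datum and $t_n=T$, gives a solution $\bar v$ of \eqref{layer} with $\|\bar v\|_m\leq M$ on $[0,T]$. Two such solutions satisfy
$$
\tfrac{\dif}{\dif t}\|\bar v-\bar v'\|^2\leq2\|\nabla_h\bar v\|_{L^\infty}\|\bar v-\bar v'\|^2.
$$
So $\bar v$ is unique and depends continuously on $u_0$ in the norm of $H$, for $\|u_0\|_m\leq R$.

Now let $\kappa_n\to\infty$ and $\|u_0^n\|_m\leq R$ be arbitrary. Let $\bar v^n$ solve \eqref{layer} with the datum $(u_0^n)^\hh$. By Lemma~\ref{lem:avg} and the continuity just proved, along a subsequence $v^n$ and $\bar v^n+(u_0^n)^\pp$ have the same limit in $C_TH$. Both sequences are bounded in $H^m$, so their difference tends to zero in $C_TH^s$. Since $S(w)$ is uniformly bounded on $H^s$, the second claim follows.
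\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $w=\kappa W$ and $Z=Z^\kappa$ be given by \eqref{wZ}. Since $S(w)$ is an isometry for $\|\cdot\|_{m+1}$, the Burkholder--Davis--Gundy inequality gives
$$
\mathbf E\|Z^\kappa(t)-Z^\kappa(s)\|_{m+1}^8\lesssim|t-s|^4\|G\|^8_{L_2(U,H^{m+1})}
$$
uniformly in $\kappa$. By Kolmogorov's criterion there is $R'\geq R$, independent of $\kappa$, such that $\|Z^\kappa\|_{C^{1/4}_TH^{m+1}}\leq R'$ with probability at least $1-\varepsilon/2$. Let $M$ and $\delta$ be given by Proposition~\ref{prop:core} for $R'$ and $T$. Almost every Brownian path satisfies \eqref{RL}. Hence for $\kappa\geq\kappa_0$ the event
$$
\Omega_\kappa=\big\{\osc_T(\kappa W)\leq\delta,\ \|Z^\kappa\|_{C^{1/4}_TH^{m+1}}\leq R'\big\}
$$
has probability at least $1-\varepsilon$. Proposition~\ref{prop:core} gives the first claim, and Theorem~\ref{thm:ws} gives the second.

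Finally, the law of any dissipative solution on $[0,T]$ dominates the measure $\mathbf P(\{u|_{[0,T]}\in\cdot\}\cap\Omega_\kappa)$. This measure has mass at least $1-\varepsilon$. It depends only on $u_0$ and on the law of $(W,Z^\kappa)$, which is the same on every stochastic basis. The last claim follows.
\end{proof}

\section{Global solutions}\label{s:global}

The bound in Theorem~\ref{thm:main} is in the same norm as the data, and the event $\Omega_\kappa$ does not depend on the data. The theorem can therefore be iterated.

\begin{theorem}\label{thm:global}
Let $m\geq3$ and suppose that \emph{(G)} holds.
\begin{enumerate}[(a)]
\item For all $R>0$ and $\varepsilon\in(0,1)$ there is a deterministic intensity $\kappa(t)$, constant on each interval $[n,n+1)$, such that with probability at least $1-\varepsilon$ we have $\tau=\infty$ for all $u_0$ with $\|u_0\|_m\leq R$.
\item There is a non-decreasing step function $K:[0,\infty)\to(0,\infty)$, depending only on $\sigma$, $m$ and $G$, with the following property. For every $u_0\in H^m$, the system \eqref{el} with
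$$
\kappa(t)=K\Big(\sup_{s\leq t}\|u(s)\|_m\Big)
$$
has a unique strong solution, and $\tau=\infty$ almost surely. Every dissipative solution starting from $u_0$ and driven by the same $\kappa$, $W$ and $B$ agrees with it for all times.
\end{enumerate}
\end{theorem}

\begin{proof}
Given $R_1>0$ and $\varepsilon\in(0,1)$, define $R_n$ and $\kappa_n$ inductively as follows. Apply Theorem~\ref{thm:main} with radius $R_n$, time $T=1$ and exceptional probability $2^{-n}\varepsilon$. Choose $\kappa_n\geq\max\{\kappa_0,\kappa_{n-1}\}$ (with $\kappa_0>0$ the threshold from this application) and $R_{n+1}>\max\{M,R_n+1\}$.

For (a), take $R_1=R$ and $\kappa(t)=\kappa_n$ on $[n-1,n)$. Apply Theorem~\ref{thm:main} to the increments of $(W,B)$ after time $n-1$. Outside an event of probability $2^{-n}\varepsilon$, all solutions with $\|u(n-1)\|_m\leq R_n$ exist up to time $n$ and satisfy $\|u(n)\|_m\leq R_{n+1}$. Summation over $n$ gives the claim.

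For (b), take $R_1=1$ and $\varepsilon=1/2$. Put $K=\kappa_n$ on $[R_n,R_{n+1})$ and $K=\kappa_1$ on $[0,1)$. Let $\vartheta_n$ be the first time at which $\|u\|_m\geq R_n$. The intensity is constant between consecutive times $\vartheta_n$. So Proposition~\ref{prop:local} constructs the solution uniquely, one interval after another, up to $\tau=\lim_n\vartheta_n$.

Let $R_n>\|u_0\|_m$. On $\{\vartheta_n<\infty\}$ we have $\|u(\vartheta_n)\|_m=R_n$, and the intensity equals $\kappa_n$ until $\vartheta_{n+1}$. The increments of $(W,B)$ after $\vartheta_n$ are again Wiener processes, independent of $\mathcal F_{\vartheta_n}$. Theorem~\ref{thm:main} therefore gives
$$
\mathbf P\big(\vartheta_n<\infty,\ \vartheta_{n+1}\leq\vartheta_n+1\big)\leq2^{-n}.
$$
By the Borel--Cantelli lemma, $\tau=\infty$ almost surely. The last statement is Theorem~\ref{thm:ws}.
\end{proof}

\appendix

\section{The layered Euler system}

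We prove the bound used in Proposition~\ref{prop:core}. Within each layer it is the classical estimate for the two dimensional Euler equations. The vertical derivative is controlled by comparing two layers.

\begin{lemma}\label{lem:2d}
Let $R,T>0$, $t_*\leq T$ and $s\in(5/2,3)$. Let $v,Z\in C_{t_*}H^s$ be horizontal, with $v$ bounded in $H^3$, $Z(0)=0$, $\|v(0)\|_{H^3}\leq R$ and $\sup_t\|Z(t)\|_{H^4}\leq R$. Suppose that
$$
v(t)=v(0)-\int_0^tQ(v,v)^\hh\,\dif r+Z(t).
$$
Then $\sup_{t\leq t_*}\|\nabla v(t)\|_{L^\infty(\T^3)}\leq A$, where $A$ depends only on $R$ and $T$.
\end{lemma}

\begin{proof}
In this proof $A$ denotes constants depending only on $R$ and $T$. Norms are taken on $\T^2$, for fixed $x_3$. We use three standard facts, see \cite{BCD11,MB02}. First, if $\partial_t\varphi+v\cdot\nabla_h\varphi=\psi$ and $\mathcal V(t)=\int_0^t\|\nabla_hv\|_{L^\infty}\dif r$, then
\begin{equation}\label{transport}
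\|\varphi(t)\|_{C^{1/2}}\leq e^{\mathcal V(t)}\Big(\|\varphi(0)\|_{C^{1/2}}+\int_0^t\|\psi\|_{C^{1/2}}\dif r\Big).
\end{equation}
Second, $\nabla_h\Delta_h^{-1}\dv_h$ is bounded on $C^{1/2}$. Third, a divergence-free field $y$ on $\T^2$ with mean $\bar y$ and vorticity $\zeta$ satisfies
\begin{equation}\label{BS}
\begin{gathered}
\|y-\bar y\|_{C^{1/2}}\lesssim\|\zeta\|_{L^\infty},\qquad\|\nabla_hy\|_{C^{1/2}}\lesssim\|\zeta\|_{C^{1/2}},\\
\|\nabla_hy\|_{L^\infty}\lesssim(1+\|\zeta\|_{L^\infty})\log(e+\|\zeta\|_{C^{1/2}}).
\end{gathered}
\end{equation}
By the Sobolev embedding, $v(0)$ is bounded by $A$ in $C^{1,1/2}(\T^3)$, and $Z(t)$ is bounded by $A$ in $C^{2,1/2}(\T^3)$.

\emph{Step 1: Horizontal derivatives.} In each layer, $y=v-Z$ solves
$$
\partial_ty+v\cdot\nabla_hv+\nabla_hq=0.
$$
Its mean over the layer is constant in time, and $\zeta=\curl_hy$ satisfies
$$
\partial_t\zeta+v\cdot\nabla_h\zeta=-v\cdot\nabla_h\curl_hZ.
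$$
By \eqref{BS}, the right hand side is bounded in $C^{1/2}$ by $A(1+\|\zeta\|_{L^\infty})$. Integration along characteristics and Gronwall's lemma give $\|\zeta\|_{L^\infty}\leq A$. Then \eqref{transport} gives $\|\zeta(t)\|_{C^{1/2}}\leq Ae^{\mathcal V(t)}$, and \eqref{BS} gives $\mathcal V'\leq A(1+\mathcal V)$. Hence $\mathcal V\leq A$ and $\|v\|_{C^{1,1/2}}\leq A$ in every layer.

\emph{Step 2: The vertical derivative.} Let $v$ and $v'$ denote the restrictions to two layers at distance $\ell$, and let $\delta$ denote differences between these layers. Then
$$
\partial_t\delta y+v\cdot\nabla_h\delta y=-v\cdot\nabla_h\delta Z-\delta v\cdot\nabla_hv'-\nabla_h\delta q.
$$
Since $\dv_h(v\cdot\nabla_h\delta v)=\dv_h(\delta v\cdot\nabla_hv)$, the pressure satisfies
$$
-\Delta_h\delta q=\dv_h\big(\delta v\cdot\nabla_h(v+v')\big).
$$
We have $\|\delta Z\|_{C^{1,1/2}}\leq A\ell$ and $\|\delta y(0)\|_{C^{1/2}}\leq A\ell$. By Step 1, the right hand side of the equation for $\delta y$ is thus bounded in $C^{1/2}$ by $A(\|\delta y\|_{C^{1/2}}+\ell)$. Now \eqref{transport} and Gronwall's lemma give $\|\delta y\|_{C^{1/2}}\leq A\ell$. Hence $|\partial_3v|\leq A$.
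\end{proof}

\end{document}
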